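# A global characterization of Dirichlet-to-Neumann maps in the Gel'fand–Calderón inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for a boundary operator to be the Dirichlet-to-Neumann map of a Schrödinger equation. We treat square integrable potentials in three dimensions, and smooth potentials supported in the closed domain in every dimension $d\ge3$. No smallness or symmetry is assumed. The conditions say only that the Faddeev functions of the operator exist near complex infinity and obey size estimates there. Consequently, if each single measurement of a linear boundary operator is produced by some potential from a suitably bounded family, then one potential produces all the measurements. The main tool is a Liouville theorem for the $\bar\partial$-equation near complex infinity.

**Mathematics Subject Classification (2020):** 35R30 (primary); 81U40, 32W05 (secondary).

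## 1. Introduction

In dimension $d\ge3$ a potential $v$ is recovered from its Dirichlet-to-Neumann map $\Phi$ by the scheme
$$\Phi\to h\to v\tag{*}$$
of Novikov [No1] and Nachman [Na]. The first step solves a linear equation on the boundary and produces the Faddeev generalized scattering amplitude $h$. The second takes the limit of $h$ at complex infinity. In [No3] Novikov made the second step effective for $d=3$, using the $\bar\partial$-equation for $h$ near complex infinity only.

These results presuppose that $\Phi$ comes from a potential. Two facts make it hard to decide whether it does.

(1) The kernel of $\Phi$ depends on $2d-2$ variables and $v$ on only $d$. So the scheme (*) may return a potential whose Dirichlet-to-Neumann map is not $\Phi$; see Example 2.1.

(2) For large potentials $h$ may be singular at finite values of the spectral parameter, called exceptional points. The $\bar\partial$-equation is then not available on the whole spectral variety.

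We show that no compatibility equations and no information on exceptional points need to be imposed. Size estimates at complex infinity already force $\Phi$ to come from a potential.

*1.1. The characterization problem.* Let $D\subset\mathbb R^d$, $d\ge3$, be a bounded Lipschitz domain such that $\mathbb R^d\setminus\bar D$ is connected. We study the equation
$$-\Delta u+vu=0\quad\text{in }D.\tag{1.1}$$
Potentials may be complex, and elements of $L^2(D)$ are extended by zero. We write $C^\infty_{\bar D}$ for the smooth functions on $\mathbb R^d$ supported in $\bar D$.

If $u\in H^1(D)$ solves (1.1), we call $(u|_{\partial D},\partial_\nu u)$ a *Cauchy pair* of $v$. If $0$ is not a Dirichlet eigenvalue, these pairs form the graph of the Dirichlet-to-Neumann map $\Phi_v$. The assertion $\Phi=\Phi_v$ always includes this spectral condition. A *boundary operator* is any bounded linear map $\Phi:H^{1/2}(\partial D)\to H^{-1/2}(\partial D)$.

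The inverse problem goes back to [G], [C], and its global uniqueness to [SU], [No1]. We consider the question of existence.

**Problem 1.1.** Find necessary and sufficient conditions for a boundary operator to be of the form $\Phi_v$.

**Remark 1.1.** Characterizations of scattering data by their properties in the complex domain were developed in [F2], [NA], [BC], [HN], [W]. Together with [No1], which transfers this theory to boundary data, these are the closest earlier works. As far as we know, their sufficient conditions involve the whole spectral variety, and therefore require smallness or hypotheses on the exceptional points.

**Remark 1.2.** For radial coefficients, strong necessary conditions were found recently in [DMMN], [CMMS]. Characterizations are known for some two-dimensional analogues, such as planar networks [CIM] and Riemann surfaces [HM].

*1.2. The Faddeev functions of a boundary operator.* Products of vectors and pairings $\langle\cdot,\cdot\rangle$ are bilinear, and $|k|$ is the Hermitian norm. Put
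$$e_k(x)=e^{ikx},\qquad \hat v(p)=(2\pi)^{-d}\int e^{ipx}v(x)\,dx,$$
$$\Sigma=\{k\in\mathbb C^d:k^2=0\},\quad \Sigma_\rho=\{k\in\Sigma:|k|>\rho\},\quad \Theta=\{(k,l)\in\Sigma^2:\operatorname{Im}k=\operatorname{Im}l\}.$$
Throughout, $\tau=\operatorname{Im}k$, so that $|k|=\sqrt2|\tau|$ on $\Sigma$. Faddeev's Green function [F1]
$$G_\tau(x)=-(2\pi)^{-d}e^{ikx}\int_{\mathbb R^d}\frac{e^{i\xi x}\,d\xi}{\xi^2+2k\xi},\qquad k\in\Sigma\setminus0,$$
depends only on $\tau$. The same symbol denotes convolution with this function.

Let $\Phi$ be a boundary operator and $W=\Phi-\Phi_0$. We regard $Wf$ as a distribution on $\mathbb R^d$ supported in $\partial D$. Following [No1], [Na], consider
$$\psi(k)=e_k+G_\tau W\psi(k),\tag{1.2}$$
$$h(k,l)=(2\pi)^{-d}\langle W\psi(k),e_{-l}\rangle,\qquad l\in\Sigma.\tag{1.3}$$
On $\partial D$, (1.2) is a linear equation in $H^{1/2}(\partial D)$. Once it is solved, the same formula defines $\psi(k)\in H^1_{loc}(\mathbb R^d)$, harmonic off $\partial D$. We put $\mu(k)=e_{-k}\psi(k)$. These functions are computed from $\Phi$ alone.

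*1.3. Final remarks.* The necessity of our conditions is essentially classical, and the new content is their sufficiency. The use of the Cauchy–Green formula on the curves $k-l=p$, for real $p$, comes from [No2], [No3]. In [No3] this requires the values of $h$ at a finite radius as boundary data. Passing to complex $p$ allows us to dispense with such data.

We do not treat $d=2$. We also do not know whether condition (B) below follows from (A) and (C).

## 2. Main new results

Consider the following conditions on a boundary operator.

**(A)** The operator $I-G_\tau W$ is invertible on $H^{1/2}(\partial D)$ for all large $k\in\Sigma$.

**(B)** $\|\mu(k)-1\|_{L^2(K)}=O(|k|^{-1})$ as $k\to\infty$, for every compact $K\subset\mathbb R^d\setminus\bar D$.

**(C)** There is $g\in L^2(\mathbb R^d)$ such that $|h(k,l)|\le g(k-l)$ for all $(k,l)\in\Theta$ with $k$ large.

Majorants such as $g$ are Borel functions with values in $[0,\infty]$, and the inequalities hold pointwise.

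**Theorem 2.1.** *Let $d=3$. A boundary operator $\Phi$ equals $\Phi_v$ for some $v\in L^2(D)$ if and only if it satisfies* (A), (B), (C). *In this case*
$$\hat v(p)=\lim_{k\to\infty,\ (k,k-p)\in\Theta}h(k,k-p),\qquad p\in\mathbb R^3.\tag{2.1}$$

Since $v-E\in L^2(D)$ for any constant $E$, the theorem covers every fixed energy. The next result does not mention the Faddeev functions.

**Theorem 2.2.** *Let $d=3$, $g_0\in L^2(\mathbb R^3)$ and $\mathcal V=\{v\in L^2(D):|\hat v|\le g_0\}$. Let $\Phi$ be a boundary operator. Suppose that, for each complex $f\in H^{1/2}(\partial D)$, the pair $(f,\Phi f)$ is a Cauchy pair of some $v_f\in\mathcal V$. Then $\Phi=\Phi_v$ for a single $v\in\mathcal V$.*

One may take $g_0=C(1+|p|)^{-m}$ with any $m>3/2$ and any $C$. This includes the bounds used in [No3].

For smooth potentials no separate condition on $h$ is needed. We obtain a converse to the construction of complex geometrical optics solutions in [SU].

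**Theorem 2.3.** *Let $d\ge3$. For a boundary operator $\Phi$ the following are equivalent.*

(i) *$\Phi=\Phi_v$ for some $v\in C^\infty_{\bar D}$.*

(ii) *Condition* (A) *holds, and $\partial_x^\alpha(\mu(k)-1)=O(|k|^{-1})$ locally uniformly in $\mathbb R^d\setminus\bar D$ for every $\alpha$.*

(iii) *There is a bounded subset $\mathcal V$ of $C^\infty_{\bar D}$ such that each pair $(f,\Phi f)$ is a Cauchy pair of some $v_f\in\mathcal V$.*

*In this case* (2.1) *holds for $p\in\mathbb R^d$.*

**Corollary 2.1.** *Let $d\ge3$. A boundary operator $\Phi$ is the voltage-to-current map of $\operatorname{div}(\gamma\nabla u)=0$ for some $\gamma>0$ with $\gamma-1\in C^\infty_{\bar D}$ if and only if* (ii) *holds, $\Phi1=0$, and the limit* (2.1) *satisfies*
$$\int p^2|\phi(p)|^2dp+\iint\hat v(p-p')\phi(p')\overline{\phi(p)}\,dp\,dp'\ge0,\qquad\phi\in\mathcal S(\mathbb R^d).\tag{2.2}$$

**Example 2.1.** Let $D$ be the unit ball of $\mathbb R^3$. Let $\Phi f=\Phi_0f-\mathrm m(f)$, where $\mathrm m(f)$ is the mean of $f$ over $\partial D$. Then (A) and (B) hold, and
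$$h(k,l)=-(2\pi^2|\tau|)^{-1}.$$
The limit (2.1) is zero but $\Phi\ne\Phi_0$, so $\Phi$ comes from no potential. This operator describes a point scatterer, cf. [GN]. The computation is in Section 8.

In this example $|h(k,l)|\le C(1+|k-l|)^{-1}$ on $\Theta$ for $|k|>1$, and this majorant lies in $L^q$ for every $q>3$. In the proof of sufficiency, $g\in L^2$ serves only to show that the limit lies in $L^2$. The rest works with $g\in L^q$ for any $2<q<3$. Thus $3$ is the threshold exponent for this rigidity.

The proof of sufficiency in Theorem 2.1 has four steps.

1. Condition (B) bounds $h(k,l)$ for complex $k-l$.
2. The limits of $h$ at infinity define an entire function, and hence a compactly supported potential $v$.
3. A Liouville theorem (Proposition 4.2) shows that $h$ is the amplitude of $v$ for large $k$.
4. This implies that $v$ is supported in $\bar D$ and that $\Phi=\Phi_v$.

## 3. Background results

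*3.1. The Green function.* We have $\Delta G_\tau=\delta$ and $G_{-\tau}(x)=G_\tau(-x)$. So $G_\tau$ is the Newton kernel plus an entire harmonic function. It maps $H^s_{comp}$ to $H^{s+2}_{loc}$, and $G_\tau\Delta w=w$ for compactly supported $w$.

The estimate of Sylvester and Uhlmann [SU] gives, for a ball $B$, for $f$ supported in $B$ and for $|k|\ge1$,
$$\|e_{-k}G_\tau(e_kf)\|_{H^m(B)}\le C_{B,m}|k|^{-1}\|f\|_{H^m(\mathbb R^d)},\qquad m=0,1,\dots\tag{3.1}$$
For $d=3$, the function $(\xi^2+2k\xi)^{-1}$ has a first order singularity on a circle and decays like $|\xi|^{-2}$. Hence it lies in $L^{5/3}$. Scaling and the Hausdorff–Young inequality give
$$\|e_{-k}G_\tau\|_{L^{5/2}(\mathbb R^3)}\le C|k|^{-1/5}.\tag{3.2}$$

The set $S_\tau=\{\zeta\in\Sigma:\operatorname{Im}\zeta=\tau\}$ is a $(d-2)$-sphere of radius $|\tau|$. Let $ds$ be its surface measure. Then
$$\frac{\partial G_\tau(x)}{\partial\tau_j}=\frac{i\pi}{(2\pi)^d|\tau|^2}\int_{S_\tau}\bar\zeta_je^{i\zeta x}ds(\zeta).\tag{3.3}$$
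To see this, write $G_\tau$ as the integral of $-(2\pi)^{-d}e^{i\zeta x}/\zeta^2$ over $\zeta=\xi+i\tau$, paired with a test function of $x$. Then use
$$\partial_{\tau_j}=i\partial_{\xi_j}-2i\partial_{\bar\zeta_j},\qquad \partial_{\bar\zeta_j}(1/\zeta^2)=2\pi\bar\zeta_j\delta(\zeta^2),\qquad \delta(\zeta^2)\,d\xi=\frac{ds}{4|\tau|^2},$$
where $\delta$ is the delta function on $\mathbb C$.

*3.2. The Faddeev functions of a potential.* They are defined by
$$\psi_v(k)=e_k+G_\tau v\psi_v(k),\qquad\mu_v(k)=e_{-k}\psi_v(k),\qquad h_v(k,l)=(2\pi)^{-d}\langle v\psi_v(k),e_{-l}\rangle.\tag{3.4}$$
Let $\mathcal V$ be a family of potentials supported in a fixed compact subset of an open ball $B$. We say that $\mathcal V$ has *type I* if $d=3$ and $|\hat v|\le g_0$ for a fixed $g_0\in L^2$. It has *type II* if it is bounded in $C^\infty$. Put $s=6$ for type I and $s=2$ for type II.

**Lemma 3.1.** *For large $k$, the operator $T=e_{-k}G_\tau ve_k$ has norm at most $1/2$ on $L^s(B)$, so that* (3.4) *has a unique solution in $H^1_{loc}$. Moreover:*

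(a) *$\mu_v(k)\to1$ in $L^\infty(B)$, and hence $h_v(k,l)\to\hat v(p)$ as $k\to\infty$ with $k-l=p\in\mathbb C^d$ fixed;*

(b) *$\|\mu_v(k)-1\|_{H^m(B')}=O(|k|^{-1})$ for every ball $B'$, with $m=0$ for type I and every $m$ for type II;*

(c) *$|h_v(k,l)|\le g(k-l)$ on $\Theta$ for large $k$, with $g\in L^2$ for type I and $g=C(1+|p|)^{-d}$ for type II.*

*All assertions are uniform in $v\in\mathcal V$.*

**Lemma 3.2.** *Let $\mathcal V$ be a family of type I or II supported in $\bar D\subset B$. Let $\Phi$ be a boundary operator such that each $(f,\Phi f)$ is a Cauchy pair of some $v_f\in\mathcal V$. Then* (A) *holds. For each large $k$ there is $v\in\mathcal V$, depending on $k$, such that $\psi(k)=\psi_v(k)$ outside $\bar D$ and $h(k,\cdot)=h_v(k,\cdot)$.*

The proofs are given in Section 8.

*3.3. The $\bar\partial$-equation.* The equation of [BC], [NA], [HN] holds for every boundary operator satisfying (A). Indeed, by (3.3), $\psi(k)$ is a $C^1$ function of large $k$ with values in $H^1_{loc}$. Let $k=k(z)$ be a holomorphic curve in $\Sigma$. Then $\partial_{\bar z}\tau=\frac i2\overline{k'}$ and $kk'=0$. Differentiating (1.2) and using its unique solvability, we obtain
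$$\partial_{\bar z}\psi(k)=-\frac{\pi}{|k|^2}\int_{S_\tau}\overline{(\zeta-k)k'}\;h(k,\zeta)\,\psi(\zeta)\,ds(\zeta).\tag{3.5}$$
The same computation applies to $\psi_v$ and $h_v$.

## 4. A Liouville theorem near complex infinity

In this section $d=3$, $2<q<3$ and $r=q/(q-1)\in(3/2,2)$. We fix a bounded even majorant $g\in L^q(\mathbb R^3)$ and put
$$\varepsilon(R)=\|g\|_{L^q}R^{1-3/q}.$$
Note that $\varepsilon(R)\to0$ as $R\to\infty$. Constants $c$ depend only on $q$, and $dA$ denotes area measure.

For a holomorphic curve $k(z)$ in $\Sigma\setminus0$ put
$$\beta_k(z)=\frac{\pi}{|k|^2}\int_{S_\tau}|(\zeta-k)k'|\,g(\zeta-k)\,ds(\zeta).\tag{4.1}$$
A $C^1$ function $u$ on $\Sigma_\rho$, with values in a Hilbert space, is called *$g$-analytic* if
$$\|\partial_{\bar z}u(k(z))\|\le\beta_k(z)\max_{\zeta\in S_\tau}\|u(\zeta)\|\tag{4.2}$$
along every holomorphic curve in $\Sigma_\rho$. Multiplication by $e^{iky}$, $y\in\mathbb R^3$, preserves this property, because $|e^{i\zeta y}|$ is constant on $S_\tau$.

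**Lemma 4.1.** *Suppose that for each $\xi\in\mathbb R^3$ the function $\xi^2+2\xi k(z)$ has at most two simple zeros. Then for every measurable $K(z)\ge0$,*
$$\int K\beta_k\,dA\le c\|g\|_{L^q}\Big(\int K^r\Big(\frac{|k'|}{|k|}\Big)^{2-r}|k|^{3-2r}dA\Big)^{1/r}.\tag{4.3}$$

**Lemma 4.2.** *If $u$ is $g$-analytic and $\rho<|k|\le T$, then*
$$\|u(k)\|\le\max_{|\zeta|=T}\|u(\zeta)\|+c\,\varepsilon(|k|)\max_{|k|\le|\zeta|\le T}\|u(\zeta)\|.\tag{4.4}$$
*In particular, if $u\to0$ at infinity, then $u=0$ for $|k|\ge R$ whenever $R>\rho$ and $c\,\varepsilon(R)<1$.*

We now parametrize the conics
$$Z_p=\{(k,l)\in\Sigma^2:k-l=p\},\qquad p\in\mathbb C^3,\ p^2\ne0.$$
Identify a vector $p$ with the binary quadratic form $(p_1+ip_2)X^2+2p_3XY-(p_1-ip_2)Y^2$, whose discriminant is $4p^2$. Then $\Sigma$ consists of the squares of linear forms. For linear forms $a,b$ we have $|ab|\asymp|a||b|$.

Factor the form $p$ as $4ab$, with $a,b$ linearly independent and $|a|=|b|$. Factoring $k-l$ as a difference of two squares, we find that $Z_p$ is parametrized bijectively by
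$$k=\frac{(\lambda a+b)^2}{\lambda},\qquad l=\frac{(\lambda a-b)^2}{\lambda},\qquad\lambda\in\mathbb C\setminus0.\tag{4.5}$$
The vector $\dot k=\lambda\,dk/d\lambda=(\lambda a+b)(\lambda a-b)/\lambda$ has simple poles at $0$ and $\infty$, and
$$|\dot k|\asymp(|k||l|)^{1/2}.\tag{4.6}$$

For the rest of the section, $F$ is a scalar $C^1$ function on $\Sigma_\rho\times\Sigma_\rho$ which is $g$-analytic in each variable and satisfies
$$|F(k,l)|\le Ce^{A|\operatorname{Im}(k-l)|}\tag{4.7}$$
for some constants $C$ and $A$.

**Lemma 4.3.** *Let $p^2\ne0$ and $R>\rho$. Put*
$$M=\sup\{|F(k,l)|:|k|,|l|\ge R,\ \operatorname{Im}(k-l)=\operatorname{Im}p\}.$$
*Let $U$ be the open subset of the $\lambda$-sphere on which $|k|,|l|>R$, including $0$ and $\infty$. Then $F|_{Z_p}$ extends continuously to $\bar U$. There is a function $F_0$, holomorphic on $U$ and continuous on $\bar U$, such that*
$$|F-F_0|\le c\,\varepsilon(R)M\quad\text{on }\bar U.\tag{4.8}$$

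Lemmas 4.1–4.3 are proved in Section 7. Denote by $F^\pm(p)$ the limits of $F$ at the two ends of $Z_p$, in either order.

**Proposition 4.1.** *The functions $F^++F^-$ and $(F^+-F^-)^2$ extend to entire functions on $\mathbb C^3$.*

*Proof.* Fix $p$ with $p^2\ne0$. For $z$ in the closed unit polydisc of $\mathbb C^4$ put
$$\Gamma(z)=e^{z_0}R_1(z_1)R_2(z_2)R_3(z_3),$$
where $R_j$ is the rotation about the $j$-th axis through a complex angle. Then $\Gamma(z)$ maps $Z_p$ onto $Z_{\Gamma(z)p}$ and maps ends to ends.

Let $(k_n,l_n)$ tend to one end of $Z_p$. The functions $f_n(z)=F(\Gamma(z)k_n,\Gamma(z)l_n)$ are uniformly bounded and converge pointwise. Apply the Cauchy–Green formula in one variable $z_j$. The curves involved satisfy the hypothesis of Lemma 4.1, with $|k'|\le c|k|$ and $|k|\asymp|k_n|$, and likewise for $l$. By (4.3), the area integral tends to zero. So the limit is separately holomorphic, and hence holomorphic, in the open polydisc.

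Using both ends, we see that the two functions in the statement are holomorphic after composition with $z\mapsto\Gamma(z)p$. This map is a submersion at $0$, because infinitesimal rotations of $p$ span $p^\perp$ and $p\notin p^\perp$. Thus both functions are holomorphic where $p^2\ne0$. They are locally bounded by (4.7), so Riemann's extension theorem applies. ∎

**Proposition 4.2.** *If $F^++F^-\equiv0$, then $F(k,l)=0$ whenever $|k|$ and $|l|$ are sufficiently large.*

*Proof.* Let $L>1$ and $R>\rho$, with $\varepsilon=\varepsilon(R)\le1$. Put
$$\eta=(200LR)^{-2},\qquad\omega(p)=e^{\eta|\operatorname{Im}p|^2},\qquad N=\sup_{|k|,|l|\ge R}\frac{|F(k,l)|}{\omega(k-l)}.$$
By (4.7), $N<\infty$. For $p_0\in\mathbb C^3$ let $E(p)=\exp\big(2i\eta(\operatorname{Im}p_0)(p-p_0)\big)$. Then
$$|E(p)|\,\omega(p)=\omega(p_0)e^{\eta|\operatorname{Im}(p-p_0)|^2}\le3\,\omega(p_0)\quad\text{for }|p-p_0|\le200LR.\tag{4.9}$$

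*Step 1: the values at infinity.* We claim that
$$|F^+(p)-F^-(p)|\le c\,\varepsilon N\omega(p)\quad\text{whenever }p^2\ne0.\tag{4.10}$$
Suppose first that $|p^2|>2R|p|$. On $Z_p$ we have $2kp=-2lp=p^2$, so $|k|,|l|>R$. Thus $U$ is the whole sphere and $F_0$ is constant. Now (4.10) follows from (4.8).

For a general $p_0$, choose a coordinate unit vector $e$ with $|ep_0|\ge|p_0|/\sqrt3$, and put $p=p_0+te$. Then $p^2=(t-t_1)(t-t_2)$, where we may assume $|t_2|\ge|p_0|/\sqrt3$. One of the circles $|t|=40R,\ 120R,\ 200R$ stays at distance at least $40R$ from both roots. On that circle $|t|\le5|t-t_2|$, so
$$|p|\le\sqrt3|t_2|+|t|\le16|t-t_2|,\qquad|p^2|\ge\tfrac{40}{16}R|p|>2R|p|.$$
Apply the maximum principle in $t$ to the entire function $E^2(F^+-F^-)^2$. With (4.9), this gives (4.10) at $p_0$.

Since $F^++F^-=0$, we conclude that $|F^\pm(p)|\le c\,\varepsilon N\omega(p)$.

*Step 2: the region $|k|,|l|\ge LR$.* Take a point of this region with $p=k-l$ and $p^2\ne0$. Let $F_0$ be as in Lemma 4.3. By (4.8) and Step 1,
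$$|F_0|\le cN\omega(p),\qquad|F_0(0)|+|F_0(\infty)|\le c\,\varepsilon N\omega(p).$$
The function $P=(F_0-F_0(0))(F_0-F_0(\infty))$ vanishes at both poles of $\dot k$. Hence $P\dot k$ is holomorphic on $U$.

If $U$ is the whole sphere, then $P=0$. Otherwise we use the maximum principle. On $\partial U$ we have $\min(|k|,|l|)=R$, so $|k||l|\le R(R+|p|)$. At the given point, $|k||l|\ge LR(R+|p|)/3$. By (4.6), at that point
$$|P|\le cL^{-1/2}(N\omega(p))^2.$$
So one of the two factors of $P$ has modulus at most $cL^{-1/4}N\omega(p)$ there. Using (4.8) again, we obtain
$$N_2:=\sup_{|k|,|l|\ge LR}\frac{|F(k,l)|}{\omega(k-l)}\le c(L^{-1/4}+\varepsilon)N.\tag{4.11}$$
The points with $p^2=0$ are included by continuity.

*Step 3: the remaining points.* Let $N_1$ be the supremum of $|F|/\omega$ over $|k|\ge LR$, $|l|\ge R$. Suppose that $R\le|k|\le LR$ and $|l|\ge R$, and put $p_0=k-l$. Apply (4.4) with $T=LR$ to the $g$-analytic function $\zeta\mapsto E(\zeta-l)F(\zeta,l)$. All points involved satisfy $|\zeta-k|\le2LR$, so (4.9) gives
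$$N\le3N_1+c\,\varepsilon N.$$
The same argument in the variable $l$ gives $N_1\le3N_2+c\,\varepsilon N$. Together with (4.11),
$$N\le c\big(L^{-1/4}+\varepsilon(R)\big)N.$$
Here $c$ is independent of $L$ and $R$. Taking both large, we get $N=0$. ∎

## 5. Finding a potential with the given boundary operator

Let $d=3$ and assume (A), (B), (C). The radius $\rho\ge1$ will be increased finitely many times.

*5.1. Estimates for complex $k-l$.* Let $u,w\in H^1_{loc}$ be harmonic outside a closed ball containing $\bar D$. Let $\chi\in C_0^\infty$ equal $1$ near that ball. Define the antisymmetric bracket
$$[u,w]=(2\pi)^{-d}\big(\langle\Delta u,w\rangle-\langle u,\Delta w\rangle\big)=(2\pi)^{-d}\int u\,(2\nabla\chi\nabla w+w\Delta\chi)\,dx.\tag{5.1}$$
Let $K$ be a compact neighbourhood of $\operatorname{supp}\nabla\chi$ outside the ball. Caccioppoli's inequality with weight $|e_l|$ gives
$$\|e_l\nabla w\|_{L^2(\operatorname{supp}\nabla\chi)}\le C|l|\,\|e_lw\|_{L^2(K)},\qquad |l|\ge1.$$
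Using antisymmetry as well, we obtain for $k,l\in\Sigma_\rho$
$$|[u,w]|\le C\min(|k|,|l|)\,e^{A|\operatorname{Im}(k-l)|}\|e_{-k}u\|_{L^2(K)}\|e_lw\|_{L^2(K)}.\tag{5.2}$$
Since $h(k,l)=[\psi(k)-e_k,e_{-l}]$, condition (B) implies
$$|h(k,l)|\le Ce^{A|\operatorname{Im}(k-l)|},\qquad k,l\in\Sigma_\rho.\tag{5.3}$$
By Lemma 3.1(b), the same estimate holds for the amplitude $h_v$ of any potential considered in Subsection 3.2.

*5.2. The potential.* By (5.3), we may take the majorant in (C) bounded and even. It then lies in $L^q$. By (3.5), $h$ is $g$-analytic in $k$, and it is holomorphic in $l$. Proposition 4.1 shows that
$$\hat v:=\tfrac12(h^++h^-)$$
is entire. It satisfies $|\hat v(p)|\le Ce^{A|\operatorname{Im}p|}$, and $|\hat v|\le g$ on $\mathbb R^3\setminus0$. By the Paley–Wiener theorem, it is the Fourier transform of a compactly supported $v\in L^2(\mathbb R^3)$.

Lemma 3.1 applies to $v$. We enlarge $g$, keeping it bounded and even, so that it also majorizes $h_v$.

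*5.3. The equality $h=h_v$.* Put
$$F(k,l)=[\psi(k),\psi_v(-l)].\tag{5.4}$$
By (3.5), $F$ is $g$-analytic in each variable. Expanding the bracket gives
$$F(k,l)=h(k,l)-h_v(-l,-k)+[\psi(k)-e_k,\ \psi_v(-l)-e_{-l}].$$
By (5.2), the last term has modulus at most $C|k|^{-1}e^{A|\operatorname{Im}(k-l)|}$. Hence (4.7) holds, and Lemma 3.1(a) gives
$$F^++F^-=h^++h^--2\hat v=0.$$
By Proposition 4.2, $F=0$ for large $k$ and $l$.

Now let $(k,l)\in\Theta$. Then $\psi(k)-\psi_v(k)=G_\tau\varphi$ and $\psi_v(-l)-e_{-l}=G_{-\tau}\varphi'$, with $\varphi,\varphi'\in H^{-1}_{comp}$. The first expression in (5.1) shows that
$$[G_\tau\varphi,G_{-\tau}\varphi']=0,\qquad[\psi_v(k),\psi_v(-l)]=0.$$
Therefore
$$F(k,l)=[\psi(k)-\psi_v(k),e_{-l}]=h(k,l)-h_v(k,l)\quad\text{on }\Theta.\tag{5.5}$$
Thus $h=h_v$ on $\Theta$ for large $k$.

*5.4. The equality $\Phi=\Phi_v$.* The functions $\psi$ and $\psi_v$ now satisfy the same linear equation (3.5). Let $K\subset\mathbb R^d\setminus\bar D$ be compact. Since $|e_{\zeta-k}|=1$ for $\zeta\in S_\tau$, the difference $\mu(k)-\mu_v(k)$ is a $g$-analytic function with values in $L^2(K)$. It tends to zero at infinity. By Lemma 4.2, with $R$ independent of $K$,
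$$\psi(k)=\psi_v(k)\quad\text{outside }\bar D,\qquad|k|\ge R.$$
Hence $v\psi_v(k)=\Delta\psi(k)=0$ outside $\bar D$. By Lemma 3.1(a), $v=0$ there.

Let $f_k=\psi(k)|_{\partial D}$. The function $w=\psi_v(k)-\psi(k)\in H^1(\mathbb R^d)$ vanishes outside $D$, and $\Delta w=v\psi_v(k)-Wf_k$. So its trace is zero and its normal derivative, taken from inside $D$, is $Wf_k$. Consequently $(f_k,\Phi f_k)$ is the Cauchy pair of $\psi_v(k)$.

We show that the $f_k$, $|k|>R$, span a dense subspace of $H^{1/2}(\partial D)$. Let $\varphi\in H^{-1/2}(\partial D)$ annihilate them, and put
$$\varphi_\tau=\big(I-(G_\tau W)^t\big)^{-1}\varphi.$$
Then $\langle\varphi_\tau,e_\zeta\rangle=\langle\varphi,f_\zeta\rangle=0$ for $\zeta\in S_\tau$. By (3.3), $\varphi_\tau$ annihilates the range of $(\partial_{\tau_j}G_\tau)W$. Hence $\partial_{\tau_j}\varphi_\tau=0$, so $\varphi_\tau$ equals a fixed $\varphi_*$ on the connected set $\sqrt2|\tau|>R$.

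For $k\in\Sigma\setminus0$, the entire function $t\mapsto\langle\varphi_*,e_{tk}\rangle$ vanishes for large $|t|$, and hence identically. Thus $\varphi_*$ annihilates all powers $(kx)^n$, which span the harmonic polynomials. Its Newton potential therefore vanishes near infinity. It then vanishes in the connected exterior of $\bar D$, on $\partial D$, and finally in $D$. So $\varphi_*=0$ and $\varphi=0$.

Suppose that $u\in H^1_0(D)$ solves (1.1). Green's formula gives $\langle\partial_\nu u,f_k\rangle=0$, so $\partial_\nu u=0$. The extension of $u$ by zero then satisfies $u=G_\tau vu$, and $u=0$ by Lemma 3.1. Thus $\Phi_v$ is defined. It agrees with $\Phi$ on a dense subspace, so $\Phi=\Phi_v$.

*5.5. Proofs of Theorems 2.1 and 2.2.* We have proved sufficiency in Theorem 2.1. Necessity and (2.1) follow from Lemmas 3.1 and 3.2 with $\mathcal V=\{v\}$.

Under the hypothesis of Theorem 2.2, the same lemmas give (A), (B), (C). So $\Phi=\Phi_v$ with $v\in L^2(D)$. They also give $|h(k,k-p)|\le g_0(p)+o(1)$ as $k\to\infty$. By (2.1), $v\in\mathcal V$. ∎

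## 6. Smooth potentials in dimension $d\ge3$

*Proof of Theorem 2.3.* Clearly (i) implies (iii). Lemmas 3.1 and 3.2 show that (iii) implies (ii), and that (i) implies (2.1).

Assume (ii). Subsection 5.1 applies in every dimension. It gives (5.3) and
$$h(k,l)=(2\pi)^{-d}\int e^{i(k-l)x}(\mu(k)-1)(\Delta\chi-2il\nabla\chi)\,dx.$$
On $\Theta$ we have $|l|=|k|$, so integration by parts yields
$$|h(k,l)|\le C_m(1+|k-l|)^{-m},\qquad(k,l)\in\Theta,\ |k|>\rho,\tag{6.1}$$
for every $m$. For $d=3$, Theorem 2.1 gives $\Phi=\Phi_v$, and $v$ is smooth by (2.1) and (6.1).

Let $d\ge4$. We use definitions (4.1), (4.2) with $g=C(1+|p|)^{-d}$. A $(d-2)$-sphere meets a ball of radius $t$ in measure $O(t^{d-2})$. Hence
$$\beta_k(z)\le C|k'|\,|k|^{-2}.\tag{6.2}$$
With this bound in place of Lemma 4.1, the proof of Lemma 4.2 gives that lemma with $\varepsilon(R)=C/R$.

*Step 1: the limit.* For real $p\ne0$, the set $Z_p$ is the quadric
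$$k=p/2+\kappa,\qquad\kappa p=0,\qquad\kappa^2=-p^2/4.$$
Its projective closure is smooth. The part at infinity is a compact connected smooth quadric of dimension $d-3\ge1$.

Near a point at infinity there are holomorphic coordinates $(\lambda,y)$ in which $\kappa=\vartheta(\lambda,y)/\lambda$, with $\vartheta$ holomorphic and nonzero. By (6.2), the bounded function $h|_{Z_p}$ satisfies
$$|\partial_{\bar\lambda}h|\le C,\qquad|\partial_{\bar y}h|\le C|\lambda|.$$
The first bound and the Cauchy–Green formula show that $h$ has a limit as $\lambda\to0$, uniformly in $y$. The second shows that the limit is holomorphic in $y$. It is therefore constant on the quadric at infinity. Call this constant $\hat v(p)$. By (6.1), $\hat v$ is the Fourier transform of a smooth function $v$.

*Step 2: compact support.* Let $p(t)=p_0+te$, $|e|=1$, be a real line missing the origin. Choose $\theta\in\Sigma$ with $|\theta|=1$ and $\theta p_0=\theta e=0$. For complex $t$ and large $s>0$ put
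$$k_s(t)=p(t)/2+s\theta-p(t)^2\bar\theta/(8s).$$
Both $k_s(t)$ and $k_s(t)-p(t)$ lie in $\Sigma$. On any compact set of $t$, for large $s$, the function $h(k_s(t),k_s(t)-p(t))$ is bounded by $Ce^{A|\operatorname{Im}t|}$ and has $\bar\partial$-derivative $O(s^{-2})$.

By the Cauchy–Green formula and Montel's theorem, $\hat v(p(t))$ extends to an entire function with the same bound. The one-dimensional Paley–Wiener theorem gives $v(x)=0$ for $|xe|>A$. Since $e$ is arbitrary, $v$ has compact support.

*Step 3: the equality $h=h_v$.* After enlarging the constant in $g$, the function $F$ of (5.4) is $g$-analytic in each variable. Identity (5.5) still holds. So $F$ is bounded on $\Theta$ for large $k$, and tends to zero at infinity on each $Z_p$ with real $p\ne0$. Let $N$ be the supremum of $|F|$ on $\Theta\cap\{|k|\ge R\}$.

Take a point of such a $Z_p$ with $|k|\ge R$. Its vector $\kappa$ lies in the complexification of a real plane orthogonal to $p$. Hence
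$$\kappa=s\theta+s'\bar\theta,\qquad\theta\in\Sigma,\quad|\theta|=1,\quad\theta p=0,\quad|s'|\le s.$$
Here $s\ge|k|/2$, since $|k|^2=|\kappa|^2+p^2/4\le2|\kappa|^2$. Choose a real unit vector $n$ orthogonal to $p$ and $\theta$. The curve
$$k(t)=k+\sqrt2\,stn-st^2\bar\theta,\qquad t\in\mathbb C,$$
lies in $Z_p$ and satisfies
$$|k(t)|^2\ge|k|^2+s^2|t|^4,\qquad|k'(t)|\le2s(1+|t|).$$
Apply the Cauchy–Green formula at $t=0$ on discs of radius tending to infinity. By (6.2), $|F(k,k-p)|\le CN/R$. The case $p=0$ follows by continuity. Thus $N=0$ for large $R$, that is, $h=h_v$ on $\Theta$ for large $k$.

Subsection 5.4 uses the dimension only through Lemmas 3.1 and 4.2. It therefore gives (i). ∎

*Proof of Corollary 2.1.* Condition (2.2) means that $v$ is real and $-\Delta+v\ge0$ on $\mathbb R^d$.

For a conductivity $\gamma$ as in the statement, the voltage-to-current map is $\Phi_v$ with $v=\gamma^{-1/2}\Delta\gamma^{1/2}$. It annihilates constants, and
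$$\int\big(|\nabla u|^2+v|u|^2\big)=\int\gamma\,|\nabla(\gamma^{-1/2}u)|^2\ge0.$$

Conversely, Theorem 2.3 gives $\Phi=\Phi_v$. The Dirichlet operator is nonnegative and has no zero eigenvalue, so it is positive. By the maximum principle, the solution $u$ of (1.1) with trace $1$ is positive. Since $\Phi1=0$, its extension by $1$ solves the equation in $\mathbb R^d$ and is smooth. Take $\gamma=u^2$. ∎

## 7. Proofs of Lemmas 4.1, 4.2, 4.3

*Proof of Lemma 4.1.* Let $Q(z,\xi)=\xi^2+2\xi k(z)$. For fixed $z$, the zero set of $Q$ is $S_\tau-k$. On this set the $\xi$-gradients of $\operatorname{Re}Q$ and $\operatorname{Im}Q$ are orthogonal and have length $2|\tau|$. Integrating $g^q|\partial_zQ|^2\delta(Q)$ in the two orders (the coarea formula) gives
$$\iint_{S_\tau-k}g(\xi)^q|\xi k'|^2\,\frac{ds\,dA}{|\tau|^2}=\int_{\mathbb R^3}g(\xi)^qn(\xi)\,d\xi\le2\|g\|_{L^q}^q,$$
where $n(\xi)$ is the number of simple zeros of $Q(\cdot,\xi)$.

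Apply Hölder's inequality, for the measure $|\tau|^{-2}ds\,dA$, to the factors $g|\xi k'|^{2/q}$ and $K|\xi k'|^{1-2/q}$. We have $(1-2/q)r=2-r>0$ and $|\xi|\le2|\tau|$, so
$$\int_{S_\tau-k}|\xi k'|^{2-r}\frac{ds}{|\tau|^2}\le c\,|k'|^{2-r}|k|^{1-r}.$$
This gives (4.3). ∎

*Proof of Lemma 4.2.* Let $n$ be a real unit vector with $nk=0$. The parabola
$$k(t)=k+2|\operatorname{Im}k|\,tn-t^2\bar k$$
lies in $\Sigma$ and satisfies
$$|k(t)|=|k|(1+|t|^2),\qquad|k'(t)|\le2|k|(1+|t|).$$
By Lemma 4.1,
$$\int_{\mathbb C}\frac{\beta_k(t)}{|t|}\,dA\le c\,\varepsilon(|k|)\Big(\int_{\mathbb C}|t|^{-r}(1+|t|)^{4-3r}dA\Big)^{1/r}.$$
The last integral converges because $3/2<r<2$. The Cauchy–Green formula at the centre of the disc $\{|k(t)|\le T\}$ now gives (4.4). For the last assertion, let $T\to\infty$ and take the supremum over $|k|\ge R$. ∎

*Proof of Lemma 4.3.* Put $\lambda=e^z$, $z\in\mathbb C/2\pi i\mathbb Z$. A fundamental solution of $\bar\partial$ on this cylinder is $(2\pi)^{-1}\coth(z/2)$. Fix $z_0$ and let $K(z)=|\coth((z_0-z)/2)|$. We claim that
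$$\int_{|k|\ge R}K^r\Big(\frac{|l|}{|k|}\Big)^{1-r/2}|k|^{3-2r}dA(z)\le cR^{3-2r}.\tag{7.1}$$

For $|\operatorname{Re}z|\ge1$, (4.5) gives $|k|\asymp|l|\asymp|p|e^{|\operatorname{Re}z|}$. The integral of $K^r$ over any band of unit width is at most $c$. Since $3-2r<0$, this part of (7.1) is bounded by a geometric series with sum at most $cR^{3-2r}$.

For $|\operatorname{Re}z|\le1$ we have
$$|l|\le c|p|,\qquad K\le c\big(|\lambda|^{-1}+|\lambda-e^{z_0}|^{-1}\big).$$
Let $-\lambda_1a$ be the orthogonal projection of $b$ on $\mathbb Ca$. Then $|\lambda a+b|\ge|a||\lambda-\lambda_1|$. With $\sigma=(R/|p|)^{1/2}$, on the region of integration we get
$$|k|\ge c^{-1}|p|\max(\sigma,|\lambda-\lambda_1|)^2.$$
This part of (7.1) is therefore at most
$$c|p|^{3-2r}\sup_{\lambda_0}\int_{\mathbb C}|\lambda-\lambda_0|^{-r}\max(\sigma,|\lambda-\lambda_1|)^{4-3r}dA(\lambda).$$
By rearrangement, the supremum is attained at $\lambda_0=\lambda_1$, where the integral equals $c\sigma^{6-4r}$. This proves (7.1). The same estimate holds with $k$ and $l$ interchanged.

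Let $f=\partial_{\bar z}(F|_{Z_p})$ on $U$ and $f=0$ elsewhere. By (4.2), $|f|\le M(\beta_k+\beta_l)$. By (4.3), (4.6) and (7.1), the function
$$w(z_0)=\frac1{2\pi}\int f(z)\coth\frac{z_0-z}{2}\,dA(z)$$
satisfies $|w|\le c\,\varepsilon(R)M$.

The part of this integral over $\{|k|,|l|>R'\}$ is at most $c\,\varepsilon(R')M$, which tends to zero as $R'\to\infty$. The remaining part has a bounded density with compact support on the cylinder, so it is continuous on the sphere. Hence $w$ is continuous on the sphere, and $\bar\partial w=f$ on the cylinder.

The function $F_0=F-w$ is bounded and holomorphic on $U\setminus\{0,\infty\}$. It therefore extends holomorphically to $U$, and it has the required properties. ∎

## 8. Proofs of Lemmas 3.1, 3.2 and verification of Example 2.1

*Proof of Lemma 3.1.* For type II, (3.1) shows that $T$ has norm $O(|k|^{-1})$ on each $H^m(B)$. The Neumann series and (3.1) give (b), and Sobolev embedding gives (a). Since $h_v(k,l)=\widehat{v\mu_v}(k-l)$, assertion (c) follows.

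For type I, the inequalities of Young and Hölder with (3.2) give
$$\|T\|\le C|k|^{-1/5}\|v\|_{L^{5/3}}$$
on both $L^6(B)$ and $L^\infty(B)$. This proves solvability and (a). Since $v\mu_v$ is bounded in $L^2$, (3.1) gives (b).

For (c), write $h_v(k,l)=\sum_{n\ge0}H_n(k-l)$, where $H_n$ is the Fourier transform of $vT^n1$. Then
$$H_0=\hat v,\qquad H_{n+1}=\hat v*(m_kH_n),\qquad m_k(p)=\int_{B-B}e^{i(p-k)x}G_\tau(x)\,dx.$$
By (3.2), $\|m_k\|_{L^2}\le\eta:=(1+2\|g_0\|_{L^2})^{-1}$ for large $k$. The Cauchy–Schwarz inequality gives $|H_{n+1}|^2\le\eta^2\,g_0^2*|H_n|^2$ on $\mathbb R^3$. So (c) holds with
$$g=\sum_{n\ge0}\eta^n\big((g_0^2)^{*(n+1)}\big)^{1/2},\qquad\|g\|_{L^2}\le\sum_{n\ge0}\eta^n\|g_0\|_{L^2}^{n+1}<\infty.\qquad∎$$

*Proof of Lemma 3.2.* Given $f$, let $v=v_f$ and let $u$ be a solution with Cauchy pair $(f,\Phi f)$. Let $Pf$ be the harmonic extension of $f$ to $D$, and extend $w=u-Pf$ by zero. Then
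$$\Delta w=vu-Wf,\qquad w+G_\tau Wf=G_\tau(vu)\quad\text{on }\mathbb R^d.\tag{8.1}$$
Thus $u-G_\tau(vu)=Pf-G_\tau Wf$ in $D$. Fixing one large $k$ and using Lemma 3.1, we get $\|u\|_{L^s(D)}\le C\|f\|_{H^{1/2}}$, with $C$ independent of $f$. Green's formula then gives
$$|\langle Wf,f'\rangle|=\Big|\int_Dvu\,Pf'\Big|\le C\|f\|_{H^{1/2}}\|Pf'\|_{L^t(D)},$$
where $t=3$ for type I and $t=2$ for type II. The map $P:H^{1/2}(\partial D)\to L^t(D)$ is compact. Hence $W^t$ and $W$ are compact.

Suppose that $f=\alpha e_k+G_\tau Wf$ on $\partial D$, with $\alpha\in\{0,1\}$ and $k$ large. The function $u_0=\alpha e_k+G_\tau Wf$ equals $Pf$ in $D$. By (8.1),
$$u_0+w=\alpha e_k+G_\tau v(u_0+w),$$
so $u_0+w=\alpha\psi_v(k)$.

For $\alpha=0$ this gives $f=0$, and (A) follows from the Fredholm alternative. For $\alpha=1$ it gives $\psi(k)=\psi_v(k)$ outside $\bar D$. Pairing the first identity in (8.1) with $e_{-l}$ gives $h(k,l)=h_v(k,l)$. ∎

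*Verification of Example 2.1.* Write $G_\tau=-(4\pi|x|)^{-1}+H_\tau$. By scaling, $H_\tau(0)$ is homogeneous of degree one in $\tau$. By (3.3), its gradient is $\tau/(4\pi|\tau|)$. Hence $H_\tau(0)=|\tau|/(4\pi)$.

The mean value property gives $G_\tau Wf=-4\pi\,\mathrm m(f)\,G_\tau$ for $|x|\ge1$. Taking means over $\partial D$ reduces (1.2) to $|\tau|\,\mathrm m(\psi)=1$, and the homogeneous equation has only the zero solution. So (A) holds, and
$$\psi(k)=e_k-4\pi|\tau|^{-1}G_\tau\quad\text{for }|x|\ge1.$$
Condition (B) follows from (3.2), and the formula for $h$ follows from (1.3). ∎

## References

[BC] R. Beals and R. R. Coifman, *Multidimensional inverse scattering and nonlinear partial differential equations*, Proc. Symp. Pure Math. **43** (1985), 45–70.

[C] A.-P. Calderón, *On an inverse boundary value problem*, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65–73.

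[CMMS] C. Castro, F. Macià, C. Meroño and D. Sánchez-Mendoza, *Characterization of Dirichlet-to-Neumann maps via the Born approximation*, arXiv:2601.11975.

[CIM] E. B. Curtis, D. Ingerman and J. A. Morrow, *Circular planar graphs and resistor networks*, Linear Algebra Appl. **283** (1998), 115–150.

[DMMN] T. Daudé, F. Macià, C. Meroño and F. Nicoleau, *Stable factorization of the Calderón problem via the Born approximation*, arXiv:2402.06321.

[F1] L. D. Faddeev, *Growing solutions of the Schrödinger equation*, Sov. Phys. Dokl. **10** (1966), 1033–1035.

[F2] L. D. Faddeev, *Inverse problem of quantum scattering theory II*, J. Sov. Math. **5** (1976), 334–396.

[G] I. M. Gel'fand, *Some problems of functional analysis and algebra*, Proc. Int. Congress of Mathematicians, Amsterdam, 1954, 253–276.

[GN] P. G. Grinevich and R. G. Novikov, *Faddeev eigenfunctions for multipoint potentials*, Eurasian J. Math. Comput. Appl. **1**(2) (2013), 76–91.

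[HM] G. Henkin and V. Michel, *On the explicit reconstruction of a Riemann surface from its Dirichlet–Neumann operator*, Geom. Funct. Anal. **17** (2007), 116–155.

[HN] G. M. Henkin and R. G. Novikov, *The $\bar\partial$-equation in the multidimensional inverse scattering problem*, Russ. Math. Surv. **42**(3) (1987), 109–180.

[Na] A. I. Nachman, *Reconstructions from boundary measurements*, Ann. Math. **128** (1988), 531–576.

[NA] A. I. Nachman and M. J. Ablowitz, *A multidimensional inverse-scattering method*, Stud. Appl. Math. **71** (1984), 243–250.

[No1] R. G. Novikov, *Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$*, Funct. Anal. Appl. **22** (1988), 263–272.

[No2] R. G. Novikov, *On non-overdetermined inverse scattering at zero energy in three dimensions*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. **5** (2006), 279–328.

[No3] R. G. Novikov, *An effectivization of the global reconstruction in the Gel'fand–Calderon inverse problem in three dimensions*, arXiv preprint, October 2008.

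[SU] J. Sylvester and G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. Math. **125** (1987), 153–169.

[W] R. Weder, *Characterization of the scattering data in multidimensional inverse scattering theory*, Inverse Problems **7** (1991), 461–489.
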